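\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\title{Rapid and Slow Mixing of Glauber Dynamics for the Six-Vertex Model\\ in the Disordered Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glauber dynamics for the six-vertex model is conjectured to mix rapidly in the disordered phase. We show that this is true in the bulk and can fail at a boundary. For \emph{all} weights in the disordered phase, we prove polynomial mixing on regions with equilibrium boundary conditions, meaning those induced by an asymptotically flat Gibbs state of a surrounding cylinder. The proof combines an irreversible chain built from the Yang--Baxter equation, a polynomial coalescence bound for noisy monotone circuits on a ring, and real stability of the transfer matrix. In contrast, if $a^2>c^2+bc$ or $b^2>c^2+ac$, then there are fixed boundary conditions on a square rotated by $45^\circ$ for which the mixing time is exponential. These weights cover the disordered phase outside a bounded set, so the conjecture is false in the generality in which it is known for square ice.
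\end{abstract}

\section{Introduction}

A state of the \emph{six-vertex model} on a region $R$ of the square lattice orients the edges incident to $R$ so that two edges enter each vertex of $R$. Call an edge \emph{occupied} if it points east or north. The occupied edges form lattice paths. A vertex has weight $a$ if none or all of its edges are occupied, weight $b$ if one path goes straight through it, and weight $c$ if one path turns there. The weight $w_R(x)$ of a state $x$ is the product of its vertex weights.

A \emph{boundary condition} is a nonnegative function $\Psi$ of the edges leaving $R$, and the Boltzmann distribution is proportional to $w_R(x)\Psi(x)$. Free boundary conditions have $\Psi\equiv1$, and fixed boundary conditions take $\Psi$ to be the indicator of a single assignment. \emph{Glauber dynamics} picks a uniformly random face touching $R$ and proposes to reverse those of its edges that are incident to $R$. The proposal is accepted with half the Metropolis probability.

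The phase diagram is governed by
\[
\Delta=\frac{a^2+b^2-c^2}{2ab}.
\]
The model is ferroelectric if $\Delta>1$ and antiferroelectric if $\Delta<-1$. It is \emph{disordered} if $|\Delta|<1$, that is, if $a,b,c$ are the sides of a triangle. Fahrbach and Randall~\cite{FR} proved slow mixing results in both ordered phases. They recorded the conjecture that Glauber dynamics mixes rapidly in the whole disordered phase, and noted that the known proofs are confined to $a=b=c$. One obstacle is that correlations are expected to decay only polynomially. Another is that the model is not monotone when $c<\max(a,b)$.

\subsection{Related Works}

For $a=b=c$ (square ice), Glauber dynamics mixes rapidly on every simply connected region with every fixed boundary condition~\cite{LRS,RT}, and on rectangles with free boundary conditions~\cite{GMP}. We know of no published polynomial bound that covers an open set of weights. Slow mixing in the ordered phases was first proved by Liu~\cite{Liu} and extended in~\cite{FR}.

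More is known about nonlocal algorithms. Cai, Liu, and Lu~\cite{CLL} gave an FPRAS for the partition function in part of the disordered phase. Chen and Liu~\cite{CL} recently covered the entire phase, using log-concavity of the polynomial that encodes a vertex. These results do not bound the mixing time of Glauber dynamics.

\subsection{Main Results}

On the cylinder $\Z\times\Z_n$, every column of horizontal edges contains the same number $N$ of eastward arrows, called the \emph{flux}. The Gibbs state of flux $N$ is the limit, as $m\to\infty$, of the Boltzmann distribution on the torus $\Z_m\times\Z_n$ conditioned on that flux. Its marginal on a region $R$ has the form $w_R\Psi$, and we call this $\Psi$ the \emph{equilibrium boundary condition of flux $N$}. The state is asymptotically flat if $N/n\to1/2$.

\begin{theorem}[Equilibrium Boundary]\label{thm:fast}
Let $a,b,c>0$ satisfy $|\Delta|<1$. There is a constant $C$ such that, for every large even $n$, the following holds for some flux $N=n/2-O(\sqrt n)$. On every region $R\subseteq\{1,\dots,n\}\times\Z_n$, Glauber dynamics with the equilibrium boundary condition of flux $N$ has mixing time at most $n^C$.
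\end{theorem}

The bound holds from the worst initial state, and $R$ may have any shape. For an arbitrary flux, Theorem~\ref{thm:poincare} gives a bound in terms of three Perron eigenvalues of the transfer matrix.

Our second result shows that some restriction on the boundary is necessary. Let
\[
\Diamond_n=\{(x,y)\in\Z^2: 0\le x+y\le 2n,\ 0\le x-y\le 2n\}.
\]

\begin{theorem}[Fixed Boundary]\label{thm:slow}
Let $a,b,c>0$ satisfy $a^2>c^2+bc$ or $b^2>c^2+ac$. There are fixed boundary conditions on $\Diamond_n$ for which Glauber dynamics has mixing time $e^{\Omega(n)}$.
\end{theorem}

The disordered phase is an unbounded strip in the coordinates $(a/c,b/c)$. The hypothesis of Theorem~\ref{thm:slow} holds at all of its points with $\max(a,b)/c>(1+\sqrt5)/2$, and at some points of every curve with $1/2<\Delta<1$. An example is $(a,b,c)=(2,2,1)$, which even lies in the tractable region of~\cite{CLL}. For such weights the same region mixes rapidly or slowly according to its boundary condition.

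Neither theorem decides the conjecture for the axis-parallel square with free or fixed boundary conditions. Note also that equilibrium boundary weights are not local, although every move of the chain is.

\subsection{Techniques}

Theorem~\ref{thm:slow} comes from \emph{wetting}. A staircase boundary can attract a lattice path even when two free paths do not bind to each other. We use the renewal analysis of pinning~\cite{Fisher} and a bottleneck between the pinned and unpinned states, as in~\cite{LT}.

The proof of Theorem~\ref{thm:fast} has three steps. First we compare Glauber dynamics with an irreversible \emph{cascade chain}, in which each vertical line is driven by the column on its left. Chains of this kind were derived from the Yang--Baxter equation in~\cite{BB,NP}, and the triangular structure goes back to~\cite{DF,BF}. We observe that the response of one line to its drive is monotone for \emph{all} weights, even when the model is not.

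Second, we show that each line forgets its initial state in polynomial time. This needs a quantitative version, for time-dependent rules on a ring, of the ergodic theorems of Liggett~\cite{Liggett} and Gray~\cite{Gray} for attractive nearest-neighbor systems. We borrow Gray's idea of following two interfaces back to their last meeting. The polynomial rate comes from a martingale argument over all time scales. It follows that a function with small Dirichlet form is nearly determined by the leftmost column, and likewise by the rightmost column.

Third, we show that these two columns are not too correlated. Real stability bounds the second singular value of the transfer matrix by Perron eigenvalues at neighboring fluxes, and the Bethe ansatz estimates of~\cite{DKKMT} control those. Zero-freeness has been used to prove other spectral gap bounds in~\cite{BGLW,RaT}.

\section{Preliminaries}\label{sec:prelim}

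Constants may depend on $a,b,c$, and $n$ is large. The \emph{mixing time} $\tau$ of a chain with transition matrix $P$ and stationary distribution $\pi$ is the first time at which it is within $1/4$ of $\pi$ in total variation from every start. The \emph{conductance} of a set $S$ is $\Phi(S)=\sum_{x\in S,y\notin S}\pi(x)P(x,y)/\pi(S)$.

\begin{theorem}[\cite{LP}]\label{thm:std}
If $\pi(S)\le1/2$, then $\tau\ge1/(4\Phi(S))$. If the chain is lazy and reversible with spectral gap $\gamma$, then $\tau\le\lceil\gamma^{-1}\log(4/\pi_{\min})\rceil$.
\end{theorem}

Next we fix notation on the cylinder. A \emph{column} of horizontal edges is a vector $\eta\in\{\pm1\}^{\Z_n}$, with $+$ for east. The vertical \emph{line} to its right is a vector $s\in\{\pm1\}^{\Z_n}$, with $+$ for south. Vertex $y$ of the line has left edge $\eta_y$, lower edge $s_y$, upper edge $s_{y+1}$, and right edge
\[
\xi_y=\eta_y+s_{y+1}-s_y.
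\]
The pair $(\eta,s)$ is \emph{valid} if every $\xi_y$ is $\pm1$. Vertex $y$ has type $c$ if $s_y\ne s_{y+1}$. Otherwise it has type $a$ if $s_y\eta_y=-1$ and type $b$ if $s_y\eta_y=1$. Let $w(\eta,s)$ be the product of these weights, or $0$ if the pair is invalid.

The \emph{transfer matrix} $T(\eta,\xi)$ is the sum of $w(\eta,s)$ over all $s$ that produce $\xi$. Its block of flux $N$ is primitive, with Perron eigenvalue $\lambda_N=\lambda_{n-N}$. Replacing $s$ by $-s$ shows that $T^\top$ is the transfer matrix with $a$ and $b$ exchanged.

A site $y$ is a \emph{peak} of $\eta$ if $(\eta_{y-1},\eta_y)=(+,-)$, a \emph{valley} if $(\eta_{y-1},\eta_y)=(-,+)$, and a \emph{slope} otherwise. Peaks and valleys are \emph{extrema}. At an extremum, $\eta^y$ denotes $\eta$ with these two arrows swapped. On columns of flux $N$, the XXZ matrix $H$ has entries $H(\eta,\eta^y)=1$ and $H(\eta,\eta)=-\Delta\cdot\#\{\text{extrema of }\eta\}$, and is zero elsewhere. Let $\psi>0$ be its unit Perron vector and $E$ the corresponding eigenvalue. For $|\Delta|<1$ we have $|E|\le2n$, so the eigenvalue equation gives
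\begin{equation}\label{eq:ratio}
\sum_y\psi(\eta^y)/\psi(\eta)\le3n.
\end{equation}

\section{Slow Mixing with Fixed Boundary Conditions}

Reflection in a vertical axis exchanges $a$ and $b$ and maps $\Diamond_n$ to a translate of itself. We may therefore assume $a^2>c^2+bc$. We construct a boundary condition that leaves one free path near an attractive wall.

\subsection{Constructing the Boundary Conditions and Cut}

Call the side $x=y$ of $\Diamond_n$ the \emph{wall}. At every wall vertex, occupy the west and north edges, both of which leave the region. Let $d=\lfloor\varepsilon n\rfloor$ for a small $\varepsilon>0$. Occupy the south edge of $(d,-d)$ and the east edge of $(n+d,n-d)$, and leave all other boundary edges empty.

At a wall vertex the ice rule forces the south and east edges to be both empty or both occupied. Hence the occupied interior edges form a single north-east path between the two marked vertices. Record the value of $x-y$ along the path as $z_0,\dots,z_{2n}$, and put $z_{-1}=z_{2n+1}=2d+1$. The states are the $\pm1$ walks with these end values, with $z_0=z_{2n}=2d$, that stay nonnegative. The side opposite the wall is out of reach.

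Off the wall, the path changes a vertex weight from $a$ to $b$ if it goes straight and from $a$ to $c$ if it turns. On the wall it turns and changes the weight from $c$ to $a$. Let $\mathbb P$ be the law of the correlated random walk that starts with $z_{-1},z_0$ as above and repeats its previous step with probability $q=b/(b+c)$. Up to a common factor, a state has weight
\[
\mathbb P(z)\,(a^2/c^2)^{\#\{k\,:\,z_k=0\}}.
\]
Write $Z(A)$ for the total weight of a set $A$ and $Z$ for the weight of all states. Our cut is the set $S$ of states whose path avoids the wall.

\subsection{Bounding the Conductance and Mixing Time}

\begin{lemma}\label{lem:pin}
If $\varepsilon$ is small enough, then $Z\ge e^{\Omega(n)}$.
\end{lemma}

\begin{proof}
Let $f_k$ be the probability that the walk, after stepping from $0$ to $1$, first returns to $0$ at total time $2k$. The walk is recurrent, so $\sum_kf_k=1$, and $f_1>0$. Each visit to the wall contributes the factor
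\[
\nu=(1-q)\frac{a^2}{c^2}=\frac{a^2}{c(b+c)}>1.
\]
Choose $\delta>0$ with $\nu\sum_kf_ke^{-\delta k}=1$. By the renewal theorem, the sequences of excursions of total length $2m$ have total weight $\Omega(e^{\delta m})$. Consider paths that go straight to the wall, make excursions for $2n-4d$ steps, and go straight to the exit. They give $Z=\Omega(q^{4d}e^{\delta(n-2d)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Since $Z(S)\le1$, Lemma~\ref{lem:pin} gives $\pi(S)\le1/2$. With $\rho=2q-1$, the process $z_k+\frac{\rho}{1-\rho}(z_k-z_{k-1})$ is a $\mathbb P$-martingale with bounded increments. Azuma's inequality gives
\[
\mathbb P\bigl(\min\nolimits_kz_k\le2\bigr)\le e^{-\Omega(n)}.
\]
It also shows that, with probability at least $1/2$, the walk can still reach the required endpoint when $O(\sqrt n)$ steps remain. Prescribing those steps gives $Z(S)\ge e^{-O(\sqrt n)}-e^{-\Omega(n)}$.

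A Glauber move changes one $z_k$ by $2$, so the chain can leave $S$ only from a state with $\min_kz_k\le2$. Therefore $\Phi(S)\le e^{-\Omega(n)}$, and Theorem~\ref{thm:std} applies.
\end{proof}

\section{Rapid Mixing with Equilibrium Boundary Conditions}

From now on $|\Delta|<1$ and $0<N<n$. Put $\theta=c^2/(ab)=a/b+b/a-2\Delta$. A state of the $n\times n$ window is $x=(\eta_0,s^1,\dots,s^n)$, and it determines the columns $\eta_1,\dots,\eta_n$. Lemma~\ref{lem:cascade} shows that $\psi$ is the left and right Perron vector of $T$. Thus the marginal of the Gibbs state on the window is
\[
\pi(x)=\lambda_N^{-n}\,\psi(\eta_0)\prod_{k=1}^nw(\eta_{k-1},s^k)\,\psi(\eta_n).
\]
By~\eqref{eq:ratio}, $\log(1/\pi_{\min})=O(n^2\log n)$. Norms below are those of $L^2(\pi)$, and
\[
\cE(f)=\sum_{\{x,x'\}}\min\{\pi(x),\pi(x')\}\,(f(x)-f(x'))^2,
\]
where the sum is over pairs that differ by reversing one face. Our goal is a Poincar\'e inequality for $\cE$.

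\subsection{The Cascade Chain}

The cascade chain runs in continuous time. The first column $\eta_0$ follows the reversible chain $Q_0$ that jumps from $\eta$ to $\eta^y$ at rate $\psi(\eta^y)/\psi(\eta)$. Each line $s=s^{k+1}$ responds to its \emph{drive} $\eta=\eta_k$ by two rules.
\begin{itemize}
\item[(R)] When $\eta$ is swapped at $y$, the arrow $s_y$ is simultaneously reset. It becomes $-$ if $y$ has become a peak and $+$ if $y$ has become a valley.
\item[(S)] The arrow $s_y$ is reversed at rate $w(\eta,s')/w(\eta,s)$, where $s'$ is the resulting line.
\end{itemize}
Both rules preserve validity. Each either leaves $\eta_{k+1}$ unchanged or swaps it at $y$, and a swap triggers (R) in the next line. The first $k$ lines evolve autonomously. We write $Q_k$ for their generator, including $\eta_0$, and put $Q=Q_n$.

\begin{lemma}\label{lem:cascade}
The vector $\psi$ is a left and right eigenvector of $T$, and $\pi$ is stationary for $Q$. In stationarity, each column process $\eta_k$ has the law of the stationary chain $Q_0$.
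\end{lemma}

\begin{proof}
Fix a valid pair $(\eta,s)$ with right column $\xi$. Let $r_y$ be the factor by which $w$ changes if we reverse $\eta_{y-1},\eta_y,s_y$, and $r'_y$ the factor if we reverse $\xi_{y-1},\xi_y,s_y$. A factor is $0$ if the result violates the ice rule. Let $e_y$ and $e'_y$ indicate that $y$ is an extremum of $\eta$ and of $\xi$. These numbers depend only on the types of vertices $y-1$ and $y$:
\[
\begin{array}{c|cccccccc}
\text{types}&aa,\,bb&ab&ba&cc&ca&cb&ac&bc\\\hline
r_y&0&\theta&0&1/\theta&0&a/b&b/a&0\\
r'_y&0&0&\theta&1/\theta&b/a&0&0&a/b\\
e_y&0&1&1&1&0&1&1&0\\
e'_y&0&1&1&1&1&0&0&1
\end{array}
\]
Put $\varphi(a)=\Delta-b/a$, $\varphi(b)=a/b-\Delta$, and $\varphi(c)=0$, where the arguments denote types. In every case, $r_y-r'_y-\Delta(e_y-e'_y)$ equals $\varphi$ of the upper vertex minus $\varphi$ of the lower vertex. Summing around the ring gives Sutherland's relation~\cite{Sut} in the form
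\begin{equation}\label{eq:suth}
H(\eta,\eta)+\sum_y(r_y-r'_y)=H(\xi,\xi).
\end{equation}

For $x=(\eta_0,s^1,\dots,s^k)$, let $W_k(x)=\psi(\eta_0)\prod_{j\le k}w(\eta_{j-1},s^j)$. We claim that for all $x'$ and all columns $\zeta$,
\begin{equation}\label{eq:inter}
\sum_{x:\,\eta_k(x)=\zeta}W_k(x)Q_k(x,x')=W_k(x')\,(H-EI)(\zeta,\eta_k(x')).
\end{equation}
For $k=0$ this is the definition of $Q_0$. Assume it for $k$. Fix a target state $(x',s)$ with last two columns $\eta,\xi$, and measure all contributions in units of $W_{k+1}(x',s)$.
\begin{itemize}
\item Entries of $Q_k$ that preserve $\eta_k$, including the diagonal, contribute $H(\eta,\eta)-E$ with $\zeta=\xi$.
\item A swap of $\eta_k$ at $y$ whose reset changes $s_y$ contributes $r_y$ with $\zeta=\xi$.
\item A swap whose reset does not change $s_y$ is possible exactly when the target has types $ab$. The source then has types $ba$, so the contribution is $1$ with $\zeta=\xi^y$.
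\item Rule (S) at $y$ contributes $1$ with $\zeta=\xi^y$ if $r'_y\ne0$. It also adds $-r'_y$ to the diagonal.
\end{itemize}
By the table, $e'_y=1$ exactly when the types are $ab$ or $r'_y\ne0$, and these cases are disjoint. So each $\xi^y$ receives $1$. By~\eqref{eq:suth}, $\xi$ receives $H(\xi,\xi)-E$. This proves the claim.

Summing~\eqref{eq:inter} over $x'$ with $k=1$ shows that $T^\top\psi$ is a positive eigenvector of $H$, hence a multiple of $\psi$. Exchanging $a$ and $b$ gives the same for $T\psi$. Multiplying~\eqref{eq:inter} by $\psi(\zeta)$ and summing over $\zeta$ gives stationarity. Finally,~\eqref{eq:inter} says that the conditional law of $x$ given $\eta_k$ intertwines $Q_0$ with $Q_k$. The last assertion is then the Rogers--Pitman criterion~\cite{RP}.
\end{proof}

\begin{lemma}\label{lem:compare}
For every $f$, we have $\|Qf\|^2\le n^{O(1)}\cE(f)$.
\end{lemma}

\begin{proof}
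The total jump rate is $O(n^2)$ by~\eqref{eq:ratio}, so
\[
\|Qf\|^2\le O(n^2)\sum_{x\ne x'}\pi(x)Q(x,x')(f(x')-f(x))^2.
\]
A transition swaps consecutive columns $\eta_k,\dots,\eta_{k'}$ at one site $y$. Suppose that it turns peaks into valleys, the other case being symmetric. Before the transition, $s^j_y=+$ for $\max(k,1)\le j\le k'$, and $s^{k'+1}_y=-$ unless $k'=n$. So the face in column $k'$ can be reversed, then the face in column $k'-1$, and so on. This writes the transition as at most $n+1$ Glauber moves.

A line between two reversed faces only changes its types from $ba$ to $ab$. By this and~\eqref{eq:ratio}, every intermediate state has probability within a factor $O(n^2)$ of $\pi(x)$. A given Glauber move is used by $O(n^2)$ transitions, since the move and $k,k'$ determine $x$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Forgetting the Interior}

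We describe the evolution of one line as a circuit. A \emph{gate} at $y\in\Z_n$ overwrites coordinate $y$ of a configuration in $\{0,1\}^{\Z_n}$. It writes a constant, a copy of a specified neighbor, or the AND or OR of the two neighbors. A \emph{noisy circuit} is a fixed sequence of gates in which each AND and OR gate is independently \emph{switched} with probability $p$. A switched AND gate writes $0$, and a switched OR gate writes $1$.

Starting from a site at the end of a stretch of gates, follow copy gates backward. The first other gate encountered is the \emph{source} of the site. A \emph{round} is a stretch of consecutive gates within which every site has a source. We prove the following in Section~\ref{sec:circuits}.

\begin{theorem}\label{thm:circuit}
For each $p\in(0,1)$ there is a constant $C$ with the following property. Let $G\ge n\ge3$. A noisy circuit that consists of at least $G^C$ rounds, each with at most $G$ gates, computes a constant map with probability at least $G^{-C}$.
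\end{theorem}

Identify $+$ with $1$ and $-$ with $0$. Rule (R) is a constant gate. By inspection of the weights, rule (S) is realized by independent Poisson clocks as follows.
\begin{itemize}
\item At a slope, $s_y$ copies $s_{y+1}$ at rate $a/b$ and copies $s_{y-1}$ at rate $b/a$.
\item At a peak there is an AND gate at rate $\theta+1/\theta$. At a valley there is an OR gate at the same rate. Each is switched with probability $p=\theta^2/(1+\theta^2)$.
\end{itemize}
Conditioned on the drive and the clock times, this is a noisy circuit.

\begin{lemma}\label{lem:line}
Let the drive be the stationary chain $Q_0$, and let $M\ge1$. The gates of one line during a time interval of length $(Mn)^{O(1)}$ compute a constant map, except with probability $2e^{-M}$.
\end{lemma}

\begin{proof}
Follow the copy gates backward from a site, stopping at its source. Since $Q_0$ is reversible, the drive and this walker form a Markov process in reversed time.

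Suppose that the walker is at a slope, say between two $+$ arrows. Until it first sits at an extremum, it moves as a free walk with rates $a/b$ and $b/a$, independent of the drive. During this time it cannot pass a $-$ arrow, and no arrow can pass it. Lifted to $\Z$, it therefore stays between the same two consecutive $-$ arrows. Their positions are determined by the drive and differ by at most $n$. The free walk lies in a given interval of length $n$ at time $t$ with probability $O(n/\sqrt t)$. So the walker reaches an extremum within time $O(n^2)$ with probability at least $1/2$.

From an extremum, by~\eqref{eq:ratio}, the walker meets an AND or OR gate within unit time with probability $\Omega(1/n)$. Hence an interval of length $Mn^4$ is a round with at most $G=O(Mn^5)$ gates, except with probability $e^{-\Omega(Mn)}$. Take $\lceil MG^C\rceil$ disjoint groups of $\lceil G^C\rceil$ such intervals, and apply a union bound and Theorem~\ref{thm:circuit}.
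\end{proof}

\begin{lemma}\label{lem:ends}
For every $f$ and $0<\varepsilon<1$, and for $j\in\{0,n\}$,
\[
\|f-\E[f\mid\eta_j]\|\le(n/\varepsilon)^{O(1)}\sqrt{\cE(f)}+\varepsilon\|f\|.
\]
\end{lemma}

\begin{proof}
Let $t_*$ be the time in Lemma~\ref{lem:line}, and run a stationary cascade chain. By Lemma~\ref{lem:cascade}, except with probability $2ne^{-M}$, the gates of line $k$ during $[(k-1)t_*,kt_*]$ compute a constant map for every $k$. On this event, any other copy with the same trajectory of $\eta_0$ and the same clocks coalesces with it, one line at a time.

Let $P_t=e^{tQ}$ with $t=nt_*$. Conditioning on the initial state, for $x,x'$ with the same first column we get
\[
|P_tf(x)-P_tf(x')|\le4ne^{-M}\pi_{\min}^{-1}\|f\|_\infty\le4ne^{-M}\pi_{\min}^{-3/2}\|f\|.
\]
This is at most $\varepsilon\|f\|$ for some $M=O(n^3+\log(1/\varepsilon))$. So $P_tf$ is within $\varepsilon\|f\|$ of a function of $\eta_0$. Since $P_t$ is a contraction of $L^2(\pi)$, we also have $\|f-P_tf\|\le t\|Qf\|$. Lemma~\ref{lem:compare} gives the case $j=0$. The case $j=n$ follows by reflecting the window, which exchanges $a$ and $b$ and does not change $\psi$.
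\end{proof}

\subsection{Decorrelating the Two Ends}

Define
\[
\kappa_N=2\log\lambda_N-\log\lambda_{N+1}-\log\lambda_{N-1}.
\]
A real polynomial is \emph{stable} if it is identically zero or has no zero with all variables in the open upper half-plane. Stability is preserved by products, differentiation, identifying variables, and setting a variable to zero~\cite{Wagner}. A nonzero quadratic form with nonnegative coefficients is stable if and only if its matrix has exactly one positive eigenvalue~\cite{COSW}.

\begin{lemma}\label{lem:gap}
The second singular value $\mu$ of $T$ at flux $N$ satisfies $\mu^2\le\lambda_{N+1}\lambda_{N-1}$.
\end{lemma}

\begin{proof}
Give each half-edge a variable that marks an incoming arrow. The polynomial of a vertex is
\[
a(z_Wz_S+z_Ez_N)+b(z_Wz_N+z_Ez_S)+c(z_Wz_E+z_Nz_S).
\]
Its Hessian has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$, and $c-a-b$, so it is stable in the disordered phase. To join two half-edges, identify their variables, differentiate once, and set the variable to zero. Hence the polynomial that encodes $A=(TT^\top)^k$ by its incoming boundary arrows is stable. So is any polynomial obtained from it by fixing some of those arrows.

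A stable form $\sum_{1\le i<j\le4}p_{ij}z_iz_j$ with $p_{ij}\ge0$ has a Hessian of nonpositive determinant. With $u^2=p_{12}p_{34}$, $v^2=p_{13}p_{24}$, $w^2=p_{14}p_{23}$ and $u,v,w\ge0$, that determinant equals
\[
-(u+v+w)(-u+v+w)(u-v+w)(u+v-w).
\]
Thus $u,v,w$ satisfy the triangle inequalities.

Let $\eta'=\eta^y$ have flux $N$. Let $\eta^+$ and $\eta^-$ be obtained by setting both swapped arrows to $+$ and to $-$. Fix all other arrows on both sides of $A$ to agree with $\eta$. The triangle inequality gives
\[
\sqrt{A(\eta,\eta)A(\eta',\eta')}-A(\eta,\eta')\le\sqrt{A(\eta^+,\eta^+)A(\eta^-,\eta^-)}\le(\lambda_{N+1}\lambda_{N-1})^k.
\]
Here we used that the norm of each block of $T$ is its Perron eigenvalue, because its left and right Perron vectors agree. It follows that the principal minor of $A$ on $\{\eta,\eta'\}$ is at most $2\lambda_N^{2k}(\lambda_{N+1}\lambda_{N-1})^k$.

Let $\phi\perp\psi$ be a unit eigenvector of $TT^\top$ with eigenvalue $\mu^2$. Choose $\eta,\eta'$ on which $\phi/\psi$ differs. Since $A\succeq\lambda_N^{2k}\psi\psi^\top+\mu^{2k}\phi\phi^\top$, the same minor is at least
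\[
(\lambda_N\mu)^{2k}\bigl(\phi(\eta)\psi(\eta')-\phi(\eta')\psi(\eta)\bigr)^2.
\]
Take $k$th roots and let $k\to\infty$.
\end{proof}

\begin{theorem}[{\cite[Theorem~2]{DKKMT}}]\label{thm:bethe}
For $|\Delta|<1$ there are constants $f_*$ and $C_1,C_2>0$ such that, for even $n$ and $N\le n/2-C_1$,
\[
\tfrac1n\log\lambda_N=f_*-(C_2+o(1))(1-2N/n)^2+O(1/n),
\]
where the $o(1)$ term tends to $0$ as $N/n\to1/2$.
\end{theorem}

\begin{lemma}\label{lem:flux}
For every large even $n$, there is a flux $N=n/2-O(\sqrt n)$ with $\kappa_N=\Omega(1/n)$.
\end{lemma}

\begin{proof}
The function $u(j)=\log\lambda_{n/2+j}$ is even. By Theorem~\ref{thm:bethe}, $u(\lceil C_1\rceil)-u(J)\ge1$ for some $J=\Theta(\sqrt n)$. Let $\kappa^*$ be the largest of the numbers $\kappa_{n/2+j}$ with $|j|<J$. Then $u(j)+\kappa^*j^2/2$ is convex and even on $[-J,J]$, so it is largest at $J$. This forces $\kappa^*\ge2/J^2$.
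\end{proof}

\subsection{Bounding the Mixing Time}

\begin{theorem}\label{thm:poincare}
If $|\Delta|<1$ and $\kappa=\min(1,\kappa_N)>0$, then $\operatorname{Var}_\pi(f)\le(n/\kappa)^{O(1)}\cE(f)$ for every $f$.
\end{theorem}

\begin{proof}
Let $f$ have mean zero, and put $f_j=\E[f\mid\eta_j]$. The columns form a stationary Markov chain whose kernel on $L^2(\psi^2)$ is unitarily equivalent to $T/\lambda_N$. Lemma~\ref{lem:gap} therefore gives $\langle f_0,f_n\rangle\le e^{-\kappa/2}\|f_0\|\|f_n\|$, and so
\[
\|f_0-f_n\|^2\ge(1-e^{-\kappa/2})\|f_0\|^2\ge\tfrac{\kappa}{3}\|f_0\|^2.
\]
By the triangle inequality, $\|f\|\le5\kappa^{-1/2}\max\{\|f-f_0\|,\|f-f_n\|\}$. Now apply Lemma~\ref{lem:ends} with $\varepsilon=\sqrt\kappa/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Take $N$ from Lemma~\ref{lem:flux}, and let $\pi_R$ be the marginal of $\pi$ on the edges incident to $R$. Apply Theorem~\ref{thm:poincare} to a function $f$ of these edges. A face reversal in the window either leaves them unchanged or acts on them as a Glauber move on $R$. A sum of minima is at most the minimum of the sums, so $\cE(f)$ is at most the corresponding form for $\pi_R$. There are $O(n^2)$ faces, so Glauber dynamics on $R$ has spectral gap $n^{-O(1)}$. Since $\min\pi_R\ge\pi_{\min}$, Theorem~\ref{thm:std} completes the proof.
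\end{proof}

\section{Coalescence of Noisy Monotone Circuits}\label{sec:circuits}

In this section we prove Theorem~\ref{thm:circuit}. Time is measured in rounds, and we extend the sequence of gates periodically to all positive times. A \emph{solution} is the trajectory of a configuration. Every gate preserves the coordinatewise order. We first show that all solutions are quickly reduced to two, and then that two switches merge these.

\subsection{Steps and Contacts}

Fix solutions $\sigma\le\sigma'$, and let $D$ be the set of sites where they differ. A gate is \emph{live} if they differ on its output. A live AND or OR gate is unswitched. Switching it moves one of the two solutions toward the other and leaves the other unchanged.

In this subsection the sites are arranged on a line. A \emph{left step} agrees with $\sigma'$ up to some point and with $\sigma$ after it. A \emph{right step} agrees with $\sigma$ first and then with $\sigma'$. A \emph{contact} of two solutions $\alpha,\beta$ is an AND or OR gate at which one of them has inputs $(1,0)$ and the other has inputs $(0,1)$. Whether a contact is switched has no effect on $\alpha$ or $\beta$.

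\begin{lemma}\label{lem:contact}
Let $\alpha$ and $\beta$ be solutions that start as a left step and a right step.
\begin{enumerate}
\item[(a)] They remain a left step and a right step.
\item[(b)] At a contact at site $y$, we have $\alpha\wedge\beta=\sigma$ and $\alpha\vee\beta=\sigma'$ at all sites other than $y$.
\item[(c)] Between OR contacts, $\alpha\wedge\beta$ is a solution. Suppose that $\alpha\wedge\beta\ne\sigma$ at time $t$ and that an OR contact has occurred. Then the last one is live, and switching it makes $\sigma=\alpha\wedge\beta$ at time $t$.
\end{enumerate}
The dual of (c) holds for $\alpha\vee\beta$, $\sigma'$, and AND contacts.
\end{lemma}

\begin{proof}
If both neighbors of the updated site lie on the same side of the step, then so does the output. Otherwise either output gives a step. This proves (a).

At a contact both neighbors lie in $D$, so $\alpha$ has inputs $(1,0)$ and $\beta$ has inputs $(0,1)$. Thus $(\alpha,\beta)=(\sigma',\sigma)$ to the left of $y$ and $(\alpha,\beta)=(\sigma,\sigma')$ to the right. This proves (b).

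Every gate other than an OR contact commutes with taking $\alpha\wedge\beta$. At an OR contact $\sigma$ has inputs $(0,0)$, and just after it $\alpha\wedge\beta$ is $\sigma$ with a $1$ written at $y$. If the last such contact were switched, then $\alpha\wedge\beta$ would equal $\sigma$ from then on. So it is live, and (c) follows.
\end{proof}

Now let $y\in D$ at the end of a round. Its source is a live AND or OR gate. Let $\alpha$ be the left step that agrees with $\sigma'$ through $y$, and $\alpha^-$ the one that stops just before $y$. Let $\beta$ be the right step that starts agreeing with $\sigma'$ at $y$ if the source is an OR gate, and just after $y$ if it is an AND gate. We call $(\alpha^-,\alpha,\beta)$ the \emph{triple at $y$}.

\begin{lemma}\label{lem:triple}
At any later time $t$, either $\alpha\wedge\beta=\sigma$, or switching one live OR gate makes $\sigma\ge\alpha\wedge\beta$ at time $t$. This gate is the last OR contact of $\alpha$ and $\beta$, or the source of $y$ if there is no such contact. The dual statement holds for $\alpha^-\vee\beta$ and $\sigma'$.
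\end{lemma}

\begin{proof}
If there is an OR contact, use Lemma~\ref{lem:contact}(c). Otherwise $\alpha\wedge\beta$ is a solution. It starts at $\sigma$ if the source is an AND gate. If the source is an OR gate, it starts at $\sigma$ with a $1$ written at $y$, and switching the source raises $\sigma$ at least this far.
\end{proof}

\subsection{Reducing to Two Solutions}

A \emph{full chain} is a sequence of configurations $\sigma_0<\dots<\sigma_n$ on the ring. Consecutive ones differ at a single site. Start a full chain at some time, let the \emph{tube} $D_i$ be the set where $\sigma_{i-1}$ and $\sigma_i$ differ, and let $k$ be the number of nonempty tubes. The tubes are disjoint and $k$ never increases.

\begin{lemma}\label{lem:cut}
When $k\ge2$, cutting the ring at a site of any other tube induces the same linear order on $D_i$. As long as some other tube survives, Lemmas~\ref{lem:contact} and~\ref{lem:triple} apply to $\sigma_{i-1}\le\sigma_i$ with this order.
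\end{lemma}

\begin{proof}
If the output of a gate lies in a tube, then so does one of its inputs. So every site of a tube is joined to the starting site of that tube by a backward path inside it. Gates act one at a time and paths move between neighbors, so paths in different tubes never cross.

Suppose that, lifted to $\Z$, we had $v<u<v'<u'<v+n$ with $v,v'\in D_i$ and $u,u'$ in other tubes. These inequalities would persist back to the start, where $v\equiv v'\pmod n$. This is impossible, which proves the first claim.

For the second, cut the ring along a backward path in another tube. The solutions $\sigma_{i-1}$ and $\sigma_i$ agree on this path. The site of the path is overwritten only as the path moves onto it from a neighbor. Hence no gate connects the two ends of the cut ring.
\end{proof}

Let $g(\ell)$ be the maximum, over starting rounds and full chains, of $\E(k-1)_+$ after $\ell$ rounds. Any chain extends to a full chain. So this bound also applies to any chain chosen as a function of the past. The next lemma is the core of the proof.

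\begin{lemma}\label{lem:decay}
There is $\varepsilon=\varepsilon(p)>0$ such that $g(\ell)\le n(G^8/\ell)^\varepsilon$ for all $\ell\ge1$.
\end{lemma}

\begin{proof}
Let $\varepsilon\le1/8$. If the bound fails, then maximizing $\ell^\varepsilon g(\ell)$ over an initial interval gives an $L\ge G^8$ with
\begin{equation}\label{eq:record}
\gamma:=g(L)>0\qquad\text{and}\qquad g(\ell)\le(L/\ell)^\varepsilon\gamma\quad\text{for }1\le\ell\le L.
\end{equation}
Fix a full chain attaining $g(L)$, and call its starting time $0$. Put $K=\lfloor L/4\rfloor$ and $\delta=5^\varepsilon-1$, so that $g(K)\le(1+\delta)\gamma$. Let $\cF_u$ record which gates up to time $u$ are switched, and let
\[
M_i(u)=\Pr(D_i(L)\ne\emptyset\mid\cF_u).
\]
We show that these martingales fluctuate very little, although most surviving tubes can be emptied by a single switch.

\medskip\noindent\emph{Step 1: the fluctuations are small.}
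The conditional variance of $M_i(L)$ given $\cF_K$ is at most the probability that tube $i$ dies during $(K,L]$. On the event $k(K)\ge2$, the number of deaths is at most $2[(k(K)-1)_+-(k(L)-1)_+]$. Therefore
\begin{equation}\label{eq:var}
\sum_i\E\bigl[\mathbf 1_{k(K)\ge2}(M_i(L)-M_i(K))^2\bigr]\le2(g(K)-\gamma)\le2\delta\gamma.
\end{equation}

\noindent\emph{Step 2: most tubes have a pivotal gate.}
Fix an integer $s\in(K,2K]$. If $k(s)\ge2$, order each $D_i(s)$ as in Lemma~\ref{lem:cut}. Let $\alpha_x$ be $\sigma_{i-1}$ raised on the first $x$ sites of $D_i(s)$, and let $\beta_x$ be $\sigma_{i-1}$ raised on all but the first $x$. Call $(i,s)$ \emph{good} if $k(L)\ge2$, tube $i$ survives to time $L$, and every $\alpha_x$ and $\beta_x$ equals $\sigma_{i-1}$ or $\sigma_i$ at time $s+K$.

Inserting the $\alpha_x$ of all tubes gives a refined chain, chosen as a function of $\cF_s$. At time $s+K$, its value of $\E(k-1)_+$ is at most $(1+\delta)\gamma$, while that of the original chain is at least $\gamma$. So the expected number of tubes in which some $\alpha_x$ is still intermediate is at most $\delta\gamma$. The same holds for the $\beta_x$. Hence
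\begin{equation}\label{eq:good}
\E\,\#\{i:(i,s)\text{ is good}\}\ge(1-2\delta)\gamma.
\end{equation}

If $(i,s)$ is good, choose $x$ with $\alpha_{x-1}=\sigma_{i-1}$ and $\alpha_x=\sigma_i$ at time $s+K$. Take the triple $(\alpha_{x-1},\alpha_x,\beta)$ at the $x$th site, so that $\beta\in\{\beta_{x-1},\beta_x\}$. At time $s+K$ either $\alpha_x\wedge\beta=\sigma_i$ or $\alpha_{x-1}\vee\beta=\sigma_{i-1}$. In both cases Lemma~\ref{lem:triple} gives a live gate whose switching empties tube $i$. We call it the \emph{pivot}. It is a source in $(s-1,s]$, or the last contact of its kind for the relevant pair. That pair is equal from time $s+K$ on and has no later contact.

\medskip\noindent\emph{Step 3: pivots cause fluctuations.}
For $\ell=1,2,4,\dots$ with $\ell\le2K$, define the window
\[
(u,v]=\begin{cases}(s-1,s+1]&\text{if }\ell=1,\\(s+\ell/2,s+\ell]&\text{if }\ell\ge2.\end{cases}
\]
These windows lie in $(K,L]$, and one of them contains the pivot. Fix $s$ and $\ell$, and put
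\[
V_i=\mathbf 1_{k(u)\ge2}\,\E[(M_i(v)-M_i(u))^2\mid\cF_u].
\]
For fixed $\ell$, each round lies in at most $2\ell$ windows. By orthogonality of martingale increments and~\eqref{eq:var},
\begin{equation}\label{eq:V}
\sum_{s,i}\E V_i\le4\ell\delta\gamma.
\end{equation}

Condition on $\cF_u$, with $k(u)\ge2$. A \emph{rule} selects at most one AND or OR gate of the window, depending on the switches up to time $v$. We require that switching the selected gate does not change the selection. A fixed gate is a rule. So is the last OR contact, or the last AND contact, within the window of the solutions from two given configurations at time $u$.

Given a rule, let $\mathcal A$ be the event that it selects a gate that is live for tube $i$. For an outcome $\omega\in\mathcal A$, let $\omega^*$ be the outcome with this gate switched. The map $\omega\mapsto\omega^*$ is injective and multiplies probabilities by $p/(1-p)$. Switching a live gate can only shrink the tube. So the probability that $\mathcal A$ occurs and the switch turns survival to time $L$ into death is
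\begin{equation}\label{eq:rule}
\E\bigl[\mathbf 1_{\mathcal A}\bigl(M_i(v)(\omega)-M_i(v)(\omega^*)\bigr)\bigm|\cF_u\bigr]
\le\Bigl(1+\frac{1-p}p\Bigr)\E\bigl[|M_i(v)-M_i(u)|\bigm|\cF_u\bigr]\le\frac{\sqrt{V_i}}p.
\end{equation}

\noindent\emph{Step 4: few rules suffice.}
We give an $\cF_u$-measurable list of $m_i$ rules, one of which selects the pivot whenever the pivot lies in the window. Take $m_i=0$ unless $k(u)\ge2$ and $D_i(u)\ne\emptyset$. If $\ell=1$, list all AND and OR gates of the window. Then
\[
\sum_i\E m_i\le2G\cdot2g(K)\le8\gamma L^{1/8}.
\]
If $\ell\ge2$, list both contact rules for each distinct pair $(\alpha_x,\beta_{x'})$ at time $u$ with $|x-x'|\le1$. The $\alpha_x$ increase with $x$ and the $\beta_x$ decrease. Suppose that at time $u$ these two sequences change value $k_i^\alpha\ge1$ and $k_i^\beta\ge1$ times. Then $m_i\le6(k_i^\alpha+k_i^\beta+1)\le9(k_i^\alpha+k_i^\beta)$. Now $\sum_ik_i^\alpha$ is the number of nonempty tubes of a refined chain after $\ell/2$ rounds, and likewise for $\beta$. So $\sum_i\E m_i\le36g(\ell/2)$. In both cases~\eqref{eq:record} gives
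\begin{equation}\label{eq:m}
\sum_i\E m_i\le72\gamma(L/\ell)^{1/8}.
\end{equation}

By~\eqref{eq:rule}, the conditional probability that $(i,s)$ is good with its pivot in this window is at most
\[
\min\{1,\ m_i\sqrt{V_i}/p\}\le p^{-2/3}m_i^{2/3}V_i^{1/3}.
\]
Sum over $i$, $s$, and $\ell$. H\"older's inequality with~\eqref{eq:good},~\eqref{eq:V}, and~\eqref{eq:m} gives
\[
(1-2\delta)K\gamma\le p^{-2/3}\sum_\ell\bigl(72K\gamma(L/\ell)^{1/8}\bigr)^{2/3}(4\ell\delta\gamma)^{1/3}
\le C_pK\gamma\,\delta^{1/3}\sum_\ell(\ell/L)^{1/4}.
\]
The last sum runs over powers of two below $L$, so it is bounded by an absolute constant. This is a contradiction once $\varepsilon$, and with it $\delta$, is small enough in terms of $p$.
\end{proof}

Call a block of rounds \emph{two-valued} if the map it computes takes at most two values.

\begin{lemma}\label{lem:two}
There is $B=G^{O(1)}$ such that any block of $B$ rounds is two-valued with probability at least $7/8$.
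\end{lemma}

\begin{proof}
By Lemma~\ref{lem:decay}, any chain has $k\le1$ after $G^{O(1)}$ rounds with probability at least $1/2$. After $n+3$ repetitions, the failure probability is at most $2^{-n-3}$. Take a union bound over one full chain through each of the $2^n$ configurations. If none fails, every configuration has the same image as the all-$0$ or the all-$1$ configuration.
\end{proof}

\subsection{Merging the Last Two Solutions}

\begin{lemma}\label{lem:merge}
Consider one round followed by three two-valued blocks. Switching at most two further gates makes this circuit compute a constant map.
\end{lemma}

\begin{proof}
Let $\bot$ and $\top$ be the solutions from the all-$0$ and all-$1$ configurations. Let the round end at time $t_0$ and the blocks at $t_1,t_2,t_3$. We may assume that $\bot\ne\top$ at time $t_3$. Then each block maps every configuration to $\bot$ or $\top$. Call a configuration at a time $t\le t_2$ \emph{low} or \emph{high} according to which of the two it equals at time $t_3$.

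Lift the circuit periodically to $\Z$, and take steps relative to $\bot\le\top$. A switch now acts on all translates of a gate. By monotonicity, the conclusions of Lemmas~\ref{lem:contact}(c) and~\ref{lem:triple} remain true as inequalities. We say that $\alpha\wedge\beta$ is \emph{attainable} at time $t$ if switching at most one live OR gate makes $\bot\ge\alpha\wedge\beta$ at that time. We define attainability of $\alpha\vee\beta$ dually.

At time $t_0$, let $\alpha_x$ equal $\top$ on $(-\infty,x]$ and $\bot$ elsewhere. Let $\beta_x$ equal $\bot$ on $(-\infty,x]$ and $\top$ elsewhere. Let $\rho_x$ be the periodic configuration that equals $\top$ on $(0,x]$ and $\bot$ on $(x,n]$. Choose $y$ with $\rho_{y-1}$ low and $\rho_y$ high, and let $(\alpha_{y-1},\alpha_y,\beta)$ be the triple at $y$. The four configurations
\[
\alpha_y\wedge\beta,\qquad\alpha_{y-1}\vee\beta,\qquad\alpha_{y-1}\wedge\beta_0,\qquad\alpha_y\vee\beta_n
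\]
are attainable at all times from $t_1$ on. For the first two this is Lemma~\ref{lem:triple}. The third starts below $\rho_{y-1}$, so by time $t_1$ it has had an OR contact or has become $\bot$. Lemma~\ref{lem:contact}(c) then applies. The fourth starts above $\rho_y$ and is handled dually.

Write $\zeta^\wedge$ for the minimum of all translates of $\zeta$ by multiples of $n$. If $(\alpha_{y-1}\vee\beta)^\wedge$ or $(\alpha_y\vee\beta_n)^\wedge$ is low at some time in $[t_1,t_2]$, then one switch makes $\top$ low and we are done. So assume that both are high throughout $[t_1,t_2]$.

If $\alpha_{y-1}$ and $\beta$ have no AND contact in the second block, then $\alpha_{y-1}\vee\beta$ is a solution there and equals $\top$ at $t_2$. In that case let $t=t_2$. Otherwise let $t$ be the moment just before such a contact. Switching at most two live OR gates leaves $\top$ unchanged and raises $\bot$ to a solution $\bot'$ with
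\[
\bot'\ge(\alpha_{y-1}\wedge\beta_0)\vee(\alpha_y\wedge\beta)\ge\alpha_y\wedge\beta_0\wedge(\alpha_{y-1}\vee\beta)\qquad\text{at time }t.
\]
In the first case this gives $\bot'\ge\alpha_y\wedge\beta_0$. In the second case, Lemma~\ref{lem:contact}(b) gives the same inequality except at the site of the contact. That site is overwritten next by an AND gate, which commutes with minima. So the inequality holds everywhere just after that gate, and we move $t$ there.

Since $\bot'$ is periodic, it is above $\alpha_{y+jn}\wedge\beta_{jn}$ for every $j$. At a site where $\bot$ and $\top$ differ, take the largest $j$ with $\beta_{jn}=1$. If $(\alpha_y\vee\beta_n)^\wedge=1$ there, then $\alpha_{y+jn}=1$, and so $\bot'=1$. Thus $\bot'\ge(\alpha_y\vee\beta_n)^\wedge$, which is high. Hence $\bot'=\top$ at time $t_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Consider the first $3B+1$ rounds. By Lemma~\ref{lem:two}, the three blocks after the first round are all two-valued with probability at least $5/8$. Lemma~\ref{lem:merge} maps each such outcome to one in which the circuit is constant, by switching at most two gates. This changes the probability of the outcome by a factor bounded in terms of $p$, and each image has $O((BG)^2)$ preimages. So the circuit is constant with probability $G^{-O(1)}$, and further gates keep it constant.
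\end{proof}

\section{Conclusion}

With equilibrium boundary conditions, Glauber dynamics mixes rapidly for every choice of weights in the disordered phase. With fixed boundary conditions, it can be exponentially slow on an open part of that phase. A general rapid mixing theorem must therefore restrict either the boundary or the weights.

Three questions remain. First, we do not reach the flux $N=n/2$ exactly. By Theorem~\ref{thm:poincare} it would be enough to show $\kappa_{n/2}\ge n^{-O(1)}$, and the error term in Theorem~\ref{thm:bethe} is too large for this. Second, the axis-parallel square with free or fixed boundary conditions is still open. The cascade chain does not preserve those measures, and that region has no staircase wall. Third, we do not know whether the inequalities $a^2\le c^2+bc$ and $b^2\le c^2+ac$ are sufficient, within the disordered phase, for rapid mixing on all simply connected regions with fixed boundary conditions.

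\begin{thebibliography}{99}\small
\bibitem{BB} A.~Borodin and A.~Bufetov. An irreversible local Markov chain that preserves the six vertex model on a torus. arXiv:1509.05070.
\bibitem{BF} A.~Borodin and P.~L. Ferrari. Anisotropic growth of random surfaces in $2+1$ dimensions. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{BGLW} S.~Bravyi, D.~Gosset, Y.~Liu, and B.~Wong. Efficient quantum algorithm for Heisenberg spin systems. arXiv:2607.14401.
\bibitem{CLL} J.-Y. Cai, T.~Liu, and P.~Lu. Approximability of the six-vertex model. \emph{SODA}, 2019.
\bibitem{CL} X.~Chen and K.~Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724.
\bibitem{COSW} Y.-B. Choe, J.~Oxley, A.~Sokal, and D.~Wagner. Homogeneous multivariate polynomials with the half-plane property. \emph{Adv. Appl. Math.} 32, 2004.
\bibitem{DF} P.~Diaconis and J.~A. Fill. Strong stationary times via a new form of duality. \emph{Ann. Probab.} 18, 1990.
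\bibitem{DKKMT} H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu, and T.~Tikhonovskaia. On the six-vertex model's free energy. \emph{Comm. Math. Phys.} 395, 2022. arXiv:2012.11675.
\bibitem{FR} M.~Fahrbach and D.~Randall. Slow mixing of Glauber dynamics for the six-vertex model in the ordered phases. arXiv:1904.01495.
\bibitem{Fisher} M.~E. Fisher. Walks, walls, wetting, and melting. \emph{J. Stat. Phys.} 34, 1984.
\bibitem{GMP} L.~A. Goldberg, R.~Martin, and M.~Paterson. Random sampling of 3-colorings in $\Z^2$. \emph{Random Structures Algorithms} 24, 2004.
\bibitem{Gray} L.~F. Gray. The positive rates problem for attractive nearest neighbor spin systems on $\Z$. \emph{Z. Wahrsch. Verw. Gebiete} 61, 1982.
\bibitem{LT} H.~Lacoin and A.~Teixeira. A mathematical perspective on metastable wetting. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{LP} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. AMS, second edition, 2017.
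\bibitem{Liggett} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{Liu} T.~Liu. Torpid mixing of Markov chains for the six-vertex model on $\Z^2$. arXiv:1809.02703.
\bibitem{LRS} M.~Luby, D.~Randall, and A.~Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31, 2001.
\bibitem{NP} M.~Nicoletti and L.~Petrov. Irreversible Markov dynamics and hydrodynamics for KPZ states in the stochastic six vertex model. arXiv:2201.12497.
\bibitem{RT} D.~Randall and P.~Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.} 41, 2000.
\bibitem{RaT} C.~Rayudu and J.~Takahashi. Spectral gap of Lee--Yang Hamiltonians. arXiv:2607.10765.
\bibitem{RP} L.~C.~G. Rogers and J.~W. Pitman. Markov functions. \emph{Ann. Probab.} 9, 1981.
\bibitem{Sut} B.~Sutherland. Two-dimensional hydrogen bonded crystals without the ice rule. \emph{J. Math. Phys.} 11, 1970.
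\bibitem{Wagner} D.~G. Wagner. Multivariate stable polynomials: theory and applications. \emph{Bull. Amer. Math. Soc.} 48, 2011.
\end{thebibliography}

\end{document}
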